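\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\title{A uniform bijection from the regions of Catalan arrangements
to generalized noncrossing partitions and clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\aA}{{\mathcal A}}
\newcommand{\iI}{{\mathcal I}}
\newcommand{\jJ}{{\mathcal J}}
\newcommand{\oO}{{\mathcal O}}
\newcommand{\ff}{{\bf f}}
\newcommand{\ii}{{\rm i}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\NC}{{\rm NC}}
\newcommand{\Park}{{\rm Park}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\id}{{\rm id}}
\newcommand{\sm}{\setminus}
\newcommand{\qed}{\hfill$\Box$}
\newenvironment{proof}[1][Proof]{\noindent\emph{#1.} }{\qed\par\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
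\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}

\begin{document}
\maketitle

\begin{abstract}
Let $\Phi$ be an irreducible crystallographic root system and $m$ a positive
integer. Athanasiadis and Tzanaki conjectured that a certain statistic on the
bounded dominant regions of the $m$th extended Catalan arrangement of $\Phi$
is distributed as the $h$-vector of the positive part of the generalized
cluster complex. This has since been confirmed by counting both sides.

We construct a bijection from the dominant regions to the $m$-element
multichains of noncrossing partitions which preserves parabolic type and
support. It explains the equality above and yields a bijection from bounded
regions to positive clusters. Neither the construction nor the proof uses the
classification of root systems. The bijection is obtained by following the
solutions of a system of polynomial equations along an explicit deformation.
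Our study of one end of the deformation proves, for all finite real reflection
groups and all $m$, the intermediate and generic strong forms of the parking
conjecture of Armstrong, Reiner and Rhoades. We also show that the word
``generic'' cannot be omitted.
\end{abstract}

\section{Introduction and results}
\label{intro}

Let $\Phi$ be an irreducible crystallographic root system of rank $\ell$ in a
Euclidean space $V$, with simple system $\Pi$, Weyl group $W$ and Coxeter
number $h$, and fix an integer $m \ge 1$. The hyperplanes
$H_{\alpha,j} = \{x \in V: (\alpha,x) = j\}$ with $\alpha \in \Phi$ and
$0 \le j \le m$ make up the extended Catalan arrangement $\aA^m_\Phi$. Let $R$
be a \emph{dominant} region of $\aA^m_\Phi$, that is, one inside the
fundamental chamber. A positive root $\alpha$ for which $H_{\alpha,m}$ is a
wall of $R$ will be called a \emph{ceiling} of $R$ if $(\alpha,x) < m$ on $R$
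and a \emph{floor} of $R$ otherwise. The \emph{support} of $R$ is the set of
$\sigma \in \Pi$ such that $(\sigma,x) < m$ on $R$. It equals $\Pi$ exactly
when $R$ is bounded.

Let $h^+_i(\Phi,m)$ be the number of bounded dominant regions with $\ell - i$
ceilings. Let $\Delta^m(\Phi)$ be the generalized cluster complex of S.~Fomin
and N.~Reading \cite{FR} and $\Delta^m_+(\Phi)$ its positive part. The
following statement was conjectured by C.A.~Athanasiadis and E.~Tzanaki
\cite[Conjecture 1.2]{AT}, who proved it for $m=1$ and for the classical
types.

\begin{theorem} {\rm (\cite{AT, Th1})}
For all $\Phi$, $m$ and $i$ we have
$h^+_i(\Phi,m) = h_i(\Delta^m_+(\Phi))$.
\label{thm:known}
\end{theorem}

The remaining cases follow from the work of M.~Thiel \cite{Th1}, which relies
on the classification. More recently T.~Douvropoulos and M.~Josuat-Verg\`es
\cite{DJV1} gave a case-free proof, by means of recursions, of finer formulas
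which count the objects on the cluster side by parabolic type. These arguments
compare numbers and do not match the objects. Bijections from dominant regions
to facets of $\Delta^m(\Phi)$ have been found for particular types; see
\cite{FKT} for type $A$. For $m=1$, D.~Armstrong, C.~Stump and H.~Thomas
\cite{AST} described a bijection to noncrossing partitions in uniform terms.
Its proof is case by case and it does not preserve the statistic in question.

The purpose of this paper is to give a bijection for all $\Phi$ and $m$, with
a case-free proof, which preserves this statistic and more. Fix a total order
on $\Pi$ and let $c$ be the product of the simple reflections in this order.
For $w \in W$ let $W_w$ be the smallest parabolic subgroup containing $w$ and
$\rk(w)$ be its rank. Write $w \le w'$ if $\rk(w) + \rk(w^{-1}w') = \rk(w')$.
Following Armstrong \cite{Ar}, let $\NC^m(W)$ be the set of multichains
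\[ \pi = (\pi_1 \le \pi_2 \le \cdots \le \pi_m), \qquad \pi_m \le c. \]
The \emph{support} of $\pi$ is the smallest $J \subseteq \Pi$ such that
$\pi_m$ lies in the standard parabolic subgroup $W_J$. We call $\pi$
\emph{positive} if its support is $\Pi$.

\begin{theorem}
The construction of Sections \ref{def} and \ref{reg}, which depends only on
the order chosen on $\Pi$, is a bijection from the set of dominant regions of
$\aA^m_\Phi$ to $\NC^m(W)$. If $R$ is mapped to $\pi$ then
\begin{enumerate}
\itemsep=0pt
\item[{\rm (i)}] $R$ and $\pi$ have the same support $J$, and
\item[{\rm (ii)}] the reflections in the ceilings of $R$ generate a subgroup
which is conjugate in $W_J$ to $W_{\pi_1}$.
\end{enumerate}
In particular, the bounded regions with $i$ ceilings are mapped onto the
positive multichains with $\rk(\pi_1) = i$.
\label{thm:main}
\end{theorem}

The multichains in the last sentence are counted by
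$h_{\ell-i}(\Delta^m_+(\Phi))$ (see Section \ref{reg}), so this is a bijective
refinement of Theorem \ref{thm:known}. It also has the following consequence.

\begin{corollary}
There is a bijection, with case-free definition and proof, from the dominant
regions of $\aA^m_\Phi$ to the facets of $\Delta^m(\Phi)$, such that for
$\sigma \in \Pi$ the facet assigned to $R$ contains $-\sigma$ if and only if
$(\sigma,x) > m$ on $R$. It restricts to a bijection from the bounded dominant
regions to the facets of $\Delta^m_+(\Phi)$.
\label{cor:main}
\end{corollary}

The bijection is geometric rather than combinatorial. We write down two
systems of $\ell$ polynomial equations of degree $mh+1$ on the complexification
$V_\CC$. Modulo $W$, the solutions of one are indexed by the dominant regions
and those of the other by $\NC^m(W)$. We join the two systems by a path and
follow the solutions. The equality of cardinalities is a consequence of this
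construction and is not used in it.

Our second main result concerns the noncrossing end of the path. Let
$\Park^m(W)$ be the set of pairs $(wW_{\pi_1}, \pi)$ with $w \in W$ and
$\pi \in \NC^m(W)$. These \emph{noncrossing parking functions} carry an action
of $W \times \ZZ_{mh}$, recalled in Section \ref{pre}. The same group acts on
$V_\CC$, with the generator of $\ZZ_{mh}$ acting as the scalar
$e^{-2\pi\ii/mh}$. Call a polynomial map $\Theta: V_\CC \to V_\CC$ a
\emph{parking map} if it is $W$-equivariant, is homogeneous of degree $mh+1$
and vanishes only at the origin.

\begin{theorem}
Let $W$ be any irreducible finite real reflection group of rank $\ell$.
\begin{enumerate}
\itemsep=0pt
\item[{\rm (i)}] The map $\Theta$ defined in {\rm (\ref{theta})} is a parking
map with $(mh+1)^\ell$ distinct fixed points.
\item[{\rm (ii)}] For every parking map with $(mh+1)^\ell$ distinct fixed
points, the set of fixed points is isomorphic to $\Park^m(W)$ as a
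$(W \times \ZZ_{mh})$-set.
\end{enumerate}
\label{thm:park}
\end{theorem}

This proves the intermediate and the generic strong forms of the parking
conjecture, posed by Armstrong, V.~Reiner and B.~Rhoades \cite{ARR} for $m=1$
and by Rhoades \cite{Rh1, Rh2} in general. They were established for the
infinite families in these papers. For the exceptional groups, as far as we
know, only the weak form, an identity of characters, was known; its
verification was completed in \cite{DJV2}. The strong form, which asserts that
\emph{every} parking map has $(mh+1)^\ell$ distinct fixed points, is false
(Example \ref{ex:strong}).

\medskip
Section \ref{pre} collects background. Theorem \ref{thm:park} is proved in
Section \ref{nc}, using an operator from the flat structure of K.~Saito
\cite{Sa} and the trivialization theorem of D.~Bessis \cite{Be}. In Section
\ref{lat} we show that the coroot lattice points of a dilated alcove index the
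solutions of a similar system. The construction there comes from the theory of
Cherednik algebras \cite{BEG, Ch}. The two systems are joined in Section
\ref{def}, and Theorem \ref{thm:main} and Corollary \ref{cor:main} are deduced
in Section \ref{reg}. Section \ref{remarks} discusses what remains open.

\section{Preliminaries}
\label{pre}

We refer to \cite{Hu} for reflection groups and to \cite{Ar} for noncrossing
partitions. All results quoted in this paper for use in proofs have case-free
proofs.

\medskip
\noindent
{\bf Root systems and Weyl groups.}
Write $\Pi = \{\sigma_1,\dots,\sigma_\ell\}$. Let $\Phi^+$ be the set of
positive roots, ordered as the root poset, $\tilde\alpha$ be the highest root
and $\check{Q}$ be the coroot lattice. The height of $\tilde\alpha$ is $h-1$.
An \emph{affine root} is a function $x \mapsto (\alpha,x) + j$ with
$\alpha \in \Phi$ and $j \in \ZZ$. The fundamental alcove $A_\circ$ is the set
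where
\[ a_0(x) = 1 - (\tilde\alpha,x) \quad {\rm and} \quad
a_i(x) = (\sigma_i,x), \ \ 1 \le i \le \ell, \]
are positive. The reflections $s_0,\dots,s_\ell$ in its walls generate the
affine Weyl group $W_a = W \ltimes \check{Q}$, which acts on the ring $S$ of
polynomial functions on $V_\CC$ by $(wf)(x) = f(w^{-1}x)$.

For a positive integer $p$, the simplex $pA_\circ$ is the set where
$b_0 = a_0 + p - 1$ and $b_i = a_i$ ($1 \le i \le \ell$) are positive. Put
$D_p = \check{Q} \cap p\overline{A_\circ}$. For $\lambda \in D_p$ let
$\Pi_\lambda \subseteq \Pi \cup \{-\tilde\alpha\}$ be the set of gradients of
those $b_i$ which vanish at $\lambda$, and let $W_\lambda$ be generated by the
reflections in $\Pi_\lambda$.

\begin{lemma} {\rm (Sommers \cite{So})}
Every antichain of $\Phi^+$ is $W$-conjugate to a subset of $\Pi$.
\label{lem:so}
\end{lemma}

For a subgroup $G$ of $W$ we write $\CC[W/G]$ for the permutation module on
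its cosets.

\begin{lemma}
If $G, G'$ are parabolic subgroups and $\CC[W/G] \cong \CC[W/G']$, then $G$
and $G'$ are conjugate.
\label{lem:char}
\end{lemma}

\begin{proof}
A Coxeter element $w$ of $G$ fixes a point of $W/G$ and hence one of $W/G'$.
Thus $G = W_w$ lies in a conjugate of $G'$. The reverse holds by symmetry.
\end{proof}

\noindent
{\bf Noncrossing partitions and clusters.}
The rank $\rk(w)$ is both the codimension of the fixed space of $w$ and its
reflection length. Setting $\pi_j = w_0 w_1 \cdots w_{j-1}$ identifies
$\NC^m(W)$ with the set of tuples $(w_0,\dots,w_m)$ such that
\[ w_0 w_1 \cdots w_m = c, \qquad \rk(w_0) + \cdots + \rk(w_m) = \ell. \]
The multichains with support contained in $J$ form the set $\NC^m(W_J)$, taken
with respect to the induced order on $J$. The group $W$ acts on $\Park^m(W)$
by left multiplication on the coset. With $\bar{w} = c w_m c^{-1}$, the
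generator of $\ZZ_{mh}$ acts \cite{Rh1} by
\begin{equation}
(wW_{w_0};\, w_0,\dots,w_m) \mapsto
(w\bar{w}^{-1} W_{\bar{w} w_0 \bar{w}^{-1}};\,
\bar{w} w_0 \bar{w}^{-1}, \bar{w}, w_1,\dots,w_{m-1}).
\label{rot}
\end{equation}

We need only the following facts on cluster complexes. Part (i) is from
\cite{FR} and part (ii) is \cite[Theorem 5.7.2]{STW}. For part (iii) see
\cite{Tz} and \cite[Chapter 5]{STW}.

\begin{theorem}
Let $\Phi$ be possibly reducible and let $c$ be bipartite.
\begin{enumerate}
\itemsep=0pt
\item[{\rm (i)}] Deleting negative roots is a bijection from the faces of
$\Delta^m(\Phi)$ whose set of negative roots is $-(\Pi \sm J)$ to the faces of
$\Delta^m_+(\Phi_J)$.
\item[{\rm (ii)}] The root configuration is a bijection from the facets of
$\Delta^m(\Phi)$ to $\NC^m(W)$.
\item[{\rm (iii)}] The number of $\pi \in \NC^m(W)$ with $\rk(\pi_1) = i$ is
$h_{\ell-i}(\Delta^m(\Phi))$.
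\end{enumerate}
\label{thm:clus}
\end{theorem}

\noindent
{\bf Regions of $\aA^m_\Phi$.}
A chain $\Phi^+ = \iI_0 \supseteq \iI_1 \supseteq \cdots \supseteq \iI_m$ of
order filters, with complements $\jJ_i$, is \emph{geometric} if
\[ (\iI_i + \iI_j) \cap \Phi^+ \subseteq \iI_{\min(i+j,\,m)}
\quad {\rm and} \quad (\jJ_i + \jJ_j) \cap \Phi^+ \subseteq \jJ_{i+j}, \]
the first for all $0 \le i, j \le m$ and the second for $i + j \le m$.

\begin{theorem} {\rm (\cite[Theorems 3.6, 3.11 and 4.2]{Ath})}
\begin{enumerate}
\itemsep=0pt
\item[{\rm (i)}] Letting $\iI_j$ be the set of $\alpha \in \Phi^+$ with
$(\alpha,x) > j$ on $R$ defines a bijection from dominant regions $R$ to
geometric chains.
\item[{\rm (ii)}] There is an explicit bijection $R \mapsto \lambda(R)$ from
dominant regions to $D_{mh+1}$ such that some element of $W$ carries
$\Pi_{\lambda(R)}$, up to signs, onto the set of floors of $R$.
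\end{enumerate}
\label{thm:ath}
\end{theorem}

\noindent
{\bf Polynomial systems.}
A zero of a polynomial map $F: V_\CC \to V_\CC$ is \emph{simple} if the
differential of $F$ is invertible there. Suppose that $\deg F \le d$. We use
B\'ezout's theorem \cite[Section 12.3]{Fu} in the following forms. The map $F$
has at most $d^\ell$ simple zeros. If it has $d^\ell$ simple zeros then it has
no other zero and its degree $d$ part vanishes only at the origin. Conversely,
if the degree $d$ part vanishes only at the origin then $F$ has $d^\ell$
zeros, counted with multiplicity.

\begin{lemma}
Let $F_\tau$ be maps of degree at most $d$ which depend polynomially on
$\tau \in \CC$. The set of $\tau$ for which $F_\tau$ has $d^\ell$ simple zeros
is empty or has finite complement. Over this set the zeros form a covering
space.
\label{lem:cover}
\end{lemma}

\begin{proof}
The set is constructible. By the implicit function theorem and B\'ezout's
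theorem it is open in the usual topology, and over it the zeros are locally
given by $d^\ell$ holomorphic functions of $\tau$ with distinct values.
\end{proof}

\section{Noncrossing partitions and fixed points}
\label{nc}

In this section we prove Theorem \ref{thm:park}, so $W$ need not be
crystallographic. Fix a nonzero $v \in V_\CC$ with $cv = e^{2\pi\ii/h} v$. It
is unique up to a scalar and lies on no reflecting hyperplane. Let
$f_1,\dots,f_\ell$ be basic invariants, with $f_\ell$ of degree $h$. The
others have smaller degree and hence vanish at $v$, and we scale $f_\ell$ so
that $f_\ell(v) = 1$. The map $\ff = (f_1,\dots,f_\ell)$ identifies $V_\CC/W$
with $\CC^\ell$. We write its points as $z = (y,t)$, where $t$ is the last
coordinate, and put $e = \partial/\partial t$.

Consider the matrix $g$ with entries $(\grad f_i, \grad f_j)$. Its entries are
invariants of degree less than $2h$, so $g = t\,\eta(y) + g_0(y)$. Its
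determinant is a reduced equation of the discriminant hypersurface, has degree
$\ell h$ and does not vanish at $\ff(v) = (0,1)$. Therefore the coefficient
$\det \eta$ of $t^\ell$ is a nonzero constant. Let $\Delta = \det g/\det\eta$
and
\[ U = g\,\eta^{-1} = t \cdot \id + g_0\,\eta^{-1}. \]
This polynomial matrix, acting on tangent vectors, is multiplication by the
Euler field in the flat structure of Saito \cite{Sa} and Dubrovin \cite{Du}.
We have
\[ \det(U(y,t) - u \cdot \id) = \Delta(y,t-u). \]
The multiset $\{u_1,\dots,u_\ell\}$ of eigenvalues of $U(z)$ is the
\emph{spectrum} of $z$, and of any $x \in \ff^{-1}(z)$. Multiplying $x$ by a
scalar $a$ multiplies its spectrum by $a^h$.

The $j$th column of $g$ is the image of $\grad f_j$ under $d\ff$. Hence for
every polynomial $P$ with $P(0) = 0$ there is a $W$-equivariant polynomial
vector field $\xi_P$ on $V_\CC$ whose image under $d\ff$ is $P(U)e$. We regard
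vector fields also as maps $V_\CC \to V_\CC$ and as derivations. The next
lemma is the standard description of $U$ in canonical coordinates \cite{Du}.

\begin{lemma}
On a dense open subset of $V_\CC$ the eigenvalues $u_1,\dots,u_\ell$ are local
coordinates and $\xi_P(u_i) = P(u_i)$.
\label{lem:can}
\end{lemma}

\begin{proof}
Since $\Delta$ is reduced and monic in $t$, the eigenvalues are generically
distinct. Near such a point $u_i = t - r_i(y)$, where $r_i(y)$ is a simple
root of $\Delta(y,\cdot)$, and $U(y,t) - u_i \cdot \id = U(y,r_i(y))$. The
image of the last matrix is spanned by the columns of $g$. These are tangent
to the discriminant, because gradients of invariants are tangent to the
reflecting hyperplanes. They are therefore annihilated by $dt - dr_i = du_i$.
Thus $du_i \circ U = u_i\,du_i$, while $du_i(e) = 1$. It follows that the
$du_i$ are linearly independent and that $du_i(P(U)e) = P(u_i)$.
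\end{proof}

By the lemma and the homogeneity of the spectrum, $h\,\xi_u$ is the identity
map and
\begin{equation}
\Theta = h\,\xi_{u^{m+1}}
\label{theta}
\end{equation}
is homogeneous of degree $mh+1$. The spectrum, and hence $\Theta$, depends on
$v$ but not on the choice of basic invariants.

We now recall how points with a given spectrum are labeled. Let $\Omega$ be
the set of $z$ whose eigenvalues all have positive real part. It is
contractible, contains $\ff(v)$ and avoids the discriminant. Let
$\widetilde\Omega$ be the component of $\ff^{-1}(\Omega)$ containing $v$. For
$z = (y,t)$ put $L_z(u) = (y,t-u)$, a point which lies on the discriminant
exactly when $u$ is in the spectrum of $z$.

Let $\zeta_0,\dots,\zeta_m \in \CC$ be distinct and let $u_* \in \CC$ have
smaller real part than all of them. Suppose that $z$ has its spectrum among
the $\zeta_j$. Then $L_z(u_*) \in \Omega$. For a loop $\gamma$ in
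$\CC \sm \{\zeta_0,\dots,\zeta_m\}$ based at $u_*$, the lift of
$L_z \circ \gamma$ which starts in $\widetilde\Omega$ ends in
$\mu_z(\gamma)\widetilde\Omega$ for a unique $\mu_z(\gamma) \in W$. With paths
composed from left to right, $\mu_z$ is a homomorphism. It sends the
counterclockwise loop $\Gamma$ around all the $\zeta_j$ to $c$.

Choose arcs $\delta_j$ from $u_*$ to $\zeta_j$, disjoint except at $u_*$. Let
$\gamma_j$ be the loop which runs along $\delta_j$, turns counterclockwise
around $\zeta_j$ and returns. Assume that
$\gamma_0 \gamma_1 \cdots \gamma_m$ is homotopic to $\Gamma$.

\begin{theorem} {\rm (Bessis \cite[Theorem 7.20]{Be})}
Let $n_0,\dots,n_m$ be nonnegative integers with sum $\ell$. The map
$z \mapsto (\mu_z(\gamma_0),\dots,\mu_z(\gamma_m))$ is a bijection from the
set of $z$ whose spectrum contains each $\zeta_j$ exactly $n_j$ times to the
set of $(w_0,\dots,w_m) \in \NC^m(W)$ with $\rk(w_j) = n_j$ for all $j$.
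\label{thm:bessis}
\end{theorem}

In \cite{Be} the spectrum is translated to have sum zero and one system of
arcs is used. Other systems differ from it by Hurwitz moves, which are
bijections on factorizations. The proof uses the number of factorizations of
$c$ into $\ell$ reflections, for which a case-free derivation is available
\cite{CD}; see \cite{Do} for a full account. The theorem implies that finitely
many points of $V_\CC$ have any given spectrum, and that the origin is the
only point with all eigenvalues zero.

\begin{proposition}
Let $P$ be a polynomial with $P(0) = 0$ and let $x \in V_\CC$.
\begin{enumerate}
\itemsep=0pt
\item[{\rm (i)}] If $\xi_P(x) = 0$ then all eigenvalues at $x$ are roots of
$P$.
\item[{\rm (ii)}] If all eigenvalues at $x$ are simple roots of $P$ then $x$
is a simple zero of $\xi_P$.
\end{enumerate}
\label{prop:zeros}
\end{proposition}

\begin{proof}
Write $\xi = \xi_P$. By Lemma \ref{lem:can} and continuity,
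$\xi(\sum_i u_i^j) = j \sum_i u_i^{j-1} P(u_i)$ holds everywhere for all
$j \ge 1$. Part (i) follows by applying Vandermonde's determinant to the
distinct eigenvalues at $x$.

For (ii), let $a$ be an eigenvalue at $x$, of multiplicity $n_a$. Since $a$ is
a simple root of $P$, there is a holomorphic function $\varphi_a$ near $a$ with
a simple zero at $a$ and $P\varphi_a' = P'(a)\varphi_a$. The functions
\[ \phi_{a,j} = \sum_{u_i \ {\rm near} \ a} \varphi_a(u_i)^j,
\qquad 1 \le j \le n_a, \]
are holomorphic near $x$, and Lemma \ref{lem:can} gives
\begin{equation}
\xi(\phi_{a,j}) = jP'(a)\,\phi_{a,j}.
\label{eigen}
\end{equation}
Their common zeros are the points with the same spectrum as $x$, so $x$ is an
isolated common zero. By (\ref{eigen}) the flow of $\xi$ preserves the common
zero set. Hence $\xi(x) = 0$.

Let $\mm$ be the maximal ideal of the ring $\oO$ of holomorphic germs at $x$.
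Choose $r \ge 1$ so that $\mm^r$ lies in the ideal generated by the
$\phi_{a,j}$. The generalized eigenspaces of the derivation $\xi$ define a
grading, by complex weights, of the finite-dimensional algebra
$\oO/\mm^{r+1}$. Choose homogeneous elements $x_1,\dots,x_\ell$ in its maximal
ideal which give a basis of $\mm/\mm^2$. The algebra is then
$\CC[x_1,\dots,x_\ell]$ truncated above degree $r$, and the weights of the
$x_i$ are the eigenvalues of the differential of $\xi$ at $x$. Suppose that
$x_1$ has weight zero. The homomorphism onto $\CC[x_1]/(x_1^{r+1})$ which
kills $x_2,\dots,x_\ell$ then kills every element of nonzero weight. By
(\ref{eigen}) it kills all $\phi_{a,j}$, and hence $x_1^r$. This contradiction
shows that the zero is simple.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:park}]
Part (i) of the proposition, for $P = u^{m+1}$, shows that $\Theta$ vanishes
only at the origin. Applying both parts to $P = u^{m+1} - u$ shows that the
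zeros of $\Theta - \id$ are simple, and that they are the points whose
eigenvalues are $0$ or $m$th roots of unity. By B\'ezout's theorem there are
$(mh+1)^\ell$ of them. This proves (i). Note that $v$ is one of these points,
since its eigenvalues all equal $1$.

Next we label the fixed points of $\Theta$. Let $u_* = -2e^{\ii\epsilon}$,
with $\epsilon > 0$ small. Let $\zeta_0 = 0$ and let $\zeta_1,\dots,\zeta_m$
be the $m$th roots of unity, listed clockwise from the direction of $u_*$. Let
$\delta_0$ be the segment from $u_*$ to $0$. For $j \ge 1$ let $\delta_j$ run
clockwise along the circle $|u| = 2$ from $u_*$ to $2\zeta_j$ and then
radially to $\zeta_j$. After a small perturbation these arcs satisfy the
hypotheses of Theorem \ref{thm:bessis}. Hence the $W$-orbits of fixed points
correspond bijectively to the elements $(w_0,\dots,w_m)$ of $\NC^m(W)$.

Let $x$ be a fixed point and $z = \ff(x)$. The lift of $L_z \circ \delta_0$
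which starts in $\widetilde\Omega$ ends at a point $x'$ of the orbit of $x$.
We claim that the stabilizer $G$ of $x'$ is $W_{w_0}$. A small loop around $0$
lifts to a path near $x'$, so $w_0 \in G$. On the other hand $G$ fixes all
$\grad f_j(x')$, so the corank of $g(z)$ is at least the rank of $G$. This
corank is at most the multiplicity $\rk(w_0)$ of the eigenvalue $0$. Since $G$
is parabolic, the claim follows. Writing $x = wx'$, we obtain a
$W$-equivariant bijection
\begin{equation}
x \mapsto (wW_{w_0};\, w_0,\dots,w_m)
\label{label}
\end{equation}
from the fixed points of $\Theta$ to $\Park^m(W)$.

Let $\omega = e^{2\pi\ii/mh}$ and $\zeta = \omega^h$, and mark with a hat the
data attached to $\hat{x} = \omega^{-1}x$. Multiplication by $\omega$ carries
$L_{\hat{z}}(u)$ to $L_z(\zeta u)$. Let $\nu$ be the path
$\theta \mapsto e^{\ii\theta}u_*$, $0 \le \theta \le 2\pi/m$. The scalar
$e^{-\ii\theta/h}$ carries $L_z(e^{\ii\theta}u_*)$ into $\Omega$ for every
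$\theta$. Hence the lift of $L_z \circ \nu$ which starts in $\widetilde\Omega$
ends in $\omega\widetilde\Omega$. It follows that the $\hat{w}_j$ and
$\omega\hat{x}'$ are computed from $z$ by using the paths
$\nu \cdot (\zeta\delta_j)$ in place of the $\delta_j$. Up to homotopy and
turns around the endpoint, these paths are
\[ \delta_{j-1} \ \ (j \ge 2), \qquad \Gamma\delta_m \ \ (j = 1), \qquad
\Gamma\gamma_m\Gamma^{-1}\delta_0 \ \ (j = 0). \]
With $\bar{w} = cw_mc^{-1}$ we get $\hat{w}_j = w_{j-1}$ for $j \ge 2$,
$\hat{w}_1 = \bar{w}$, $\hat{w}_0 = \bar{w}w_0\bar{w}^{-1}$ and
$\omega\hat{x}' = \bar{w}x'$. Thus $\hat{x} = w\bar{w}^{-1}\hat{x}'$, in
agreement with (\ref{rot}). This proves (ii) for $\Theta$.

Finally we pass to any other parking map $\Theta'$ with $(mh+1)^\ell$ fixed
points, as in \cite{Rh2}. Apply Lemma \ref{lem:cover} to
$(1-\tau)\Theta + \tau\Theta' - \id$. The group $W \times \ZZ_{mh}$ acts
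fiberwise on the resulting covering, whose base is connected. Hence the fibers
over $0$ and $1$ are isomorphic.
\end{proof}

\begin{example} {\rm
Let $W$ have type $B_3$ and $m = 1$, and let $\Theta'$ have components
\[ x_i^7 - \tfrac{3}{2}\,x_i^3\,(x_1^4 + x_2^4 + x_3^4), \qquad i = 1,2,3. \]
A zero with exactly $r \ge 1$ nonzero coordinates would force $3r/2 = 1$, so
$\Theta'$ is a parking map. If $a^6 = -1/2$ then $(a,a,0)$ is a fixed point.
There the differential of $\Theta'$ multiplies $(1,-1,0)$ by
$7a^6 - 9a^6 = 1$. This zero of $\Theta' - \id$ is not simple, so $\Theta'$
has fewer than $7^3$ fixed points. \qed}
\label{ex:strong}
\end{example}

\section{Coroot lattice points and a complete intersection}
\label{lat}

From now on $\Phi$ is crystallographic. In this section $p$ is any positive
integer prime to $h$ and $k = p/h$. For $\kappa \in \CC$ consider the
operators
\[ T_i f = s_i f + \kappa\,\frac{f - s_i f}{a_i}, \qquad 0 \le i \le \ell, \]
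on $S$. The operators $T_1,\dots,T_\ell$ satisfy the Coxeter relations of $W$,
since they come from the polynomial representation of the graded affine Hecke
algebra \cite{Lu}. We call the resulting action of $W$ the
\emph{$\kappa$-action}. It is linear over $S^W$, preserves the filtration by
degree and agrees with the usual action on leading forms. Its invariants are
the usual ones, because $a_i(T_if - f) = (a_i - \kappa)(s_if - f)$. The
identity
\[ T_i(f f') = (s_i f)\,T_i f' + \kappa\,\frac{f - s_i f}{a_i}\,f' \]
shows that a $T_i$-stable subspace generates a $T_i$-stable ideal.

We identify a polynomial map $F: V_\CC \to V_\CC$ with the linear map
$V_\CC^* \to S$, $\phi \mapsto \phi \circ F$. We call $F$
\emph{$\kappa$-equivariant} if this linear map intertwines the usual action on
$V_\CC^*$ with the $\kappa$-action on $S$. For $\kappa = 0$ this is ordinary
equivariance.

Let $x_0 \in V$ be the point with $(\sigma_i,x_0) = k$ for all $i$. For
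$\lambda \in D_p$ put
\[ Z_\lambda = \{ w(x_0 - \lambda): \ w \in W, \
w\Pi_\lambda \subseteq \Phi^+ \}, \qquad
Z = \bigcup_{\lambda \in D_p} Z_\lambda. \]
We write $\CC[X]$ for the ring of functions on a finite subset $X$ of $V_\CC$,
viewed as a quotient of $S$.

\begin{theorem}
The set $Z$ has $p^\ell$ elements, and distinct sets $Z_\lambda$ lie in
distinct $W$-orbits. Moreover:
\begin{enumerate}
\itemsep=0pt
\item[{\rm (i)}] Each $W_\lambda$ is parabolic, and the $k$-action induces on
$\CC[Z_\lambda]$ the structure of a $W$-module isomorphic to
$\CC[W/W_\lambda]$.
\item[{\rm (ii)}] Up to a scalar there is a unique nonzero $k$-equivariant map
of degree at most $p$ which vanishes on $Z$. Its zeros are simple and form the
set $Z$.
\end{enumerate}
\label{thm:lat}
\end{theorem}

The space $\CC[Z]$ is the finite-dimensional spherical module of the
trigonometric Cherednik algebra \cite{Ch, OY}, and its associated graded
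module is the one studied in \cite{BEG}. The theorem is thus close to known
results. We give a direct proof in order to avoid any use of the
classification. Throughout the proof $\kappa = k$ unless stated otherwise, and
\emph{stable} means stable under all of $T_0,\dots,T_\ell$.

An affine root $\beta = (\alpha,\cdot) + j$ takes the value
$k\,{\rm ht}(\alpha) + j$ at $x_0$. Since $0 < |{\rm ht}(\alpha)| < h$ and $p$
is prime to $h$, we have
\begin{equation}
\beta(x_0) \ne 0, \qquad {\rm and} \qquad
\beta(x_0) = k \iff \beta \in \{b_0,\dots,b_\ell\}.
\label{key}
\end{equation}
For an alcove $B = w^{-1}A_\circ$, where $w \in W_a$, put $x_B = wx_0$. These
points are distinct by (\ref{key}). Every alcove has the form
$\lambda + w^{-1}A_\circ$ for unique $\lambda \in \check{Q}$ and $w \in W$,
and then $x_B = w(x_0 - \lambda)$. It lies in $pA_\circ$ if and only if
$\lambda \in D_p$ and $w\Pi_\lambda \subseteq \Phi^+$. Hence
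$Z = \{x_B: B \subseteq pA_\circ\}$, and the first sentence of the theorem
follows.

Let $B = w^{-1}A_\circ$ with $w \in W_a$, and let $\beta = w^{-1}a_i$. Then
$\beta$ is positive on $B$ and defines the wall between $B$ and
$B' = w^{-1}s_iA_\circ$. We have $x_{B'} = s_ix_B$ and
$a_i(x_B) = \beta(x_0)$. Also
\begin{equation}
a_i\,T_i f = kf + (a_i - k)\,s_i f.
\label{inter}
\end{equation}
If $B \subseteq pA_\circ$ then either $B' \subseteq pA_\circ$ or
$a_i(x_B) = k$, by (\ref{key}). So (\ref{inter}) shows that the ideal $I$ of
polynomials vanishing on $Z$ is stable. Likewise the ideal of each $Z_\lambda$
is stable under $T_1,\dots,T_\ell$.

\medskip
\begin{proof}[Proof of Theorem \ref{thm:lat} (i)]
The point $x_0 - \lambda$ lies on no reflecting hyperplane, and all roots in
$\Pi_\lambda$ take the value $k > 0$ on it. Thus $\Pi_\lambda$ is an antichain
in the positive system determined by this point. By Lemma \ref{lem:so} it is a
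simple system of a parabolic subsystem $\Phi_\lambda$.

The set $Y = \{w \in W: w\Pi_\lambda \subseteq \Phi^+\}$ is a system of
representatives for $W/W_\lambda$. Let $w \in Y$ and $1 \le i \le \ell$. If
$\sigma_i \in w\Pi_\lambda$ then $s_i$ fixes the coset of $w$. Otherwise
$s_iw \in Y$ and $\sigma_i \notin w\Phi_\lambda$. Consider the pairs
$(\kappa,x) \in \CC \times V_\CC$ with $(\alpha,x) = \kappa$ for
$\alpha \in \Pi_\lambda$ and $(\alpha,x) \ne 0$ for
$\alpha \in \Phi \sm \Phi_\lambda$. They form the complement of finitely many
hyperplanes in a complex vector space, hence a connected set. For each pair
define operators on the functions $f: Y \to \CC$ by $(T_if)(w) = f(w)$ if
$\sigma_i \in w\Pi_\lambda$, and otherwise by
\[ (T_if)(w) = f(s_iw) + \kappa\,\frac{f(w) - f(s_iw)}{(\sigma_i,wx)}. \]
For $\kappa \ne 0$ the points $wx$ are distinct and these are the operators
induced by the $\kappa$-action on $\CC[\{wx: w \in Y\}]$. By continuity they
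define a representation of $W$ for every pair, and its character is constant.
The pair $(k, x_0 - \lambda)$ gives $\CC[Z_\lambda]$. Pairs with $\kappa = 0$
exist because $\Phi_\lambda$ is parabolic, and they give $\CC[W/W_\lambda]$.
\end{proof}

\begin{lemma}
A nonzero stable ideal $I' \subseteq I$ generates the maximal ideal of the
local ring at each point of $Z$.
\label{lem:local}
\end{lemma}

\begin{proof}
For $B = w^{-1}A_\circ$ let $I'_B$ be the ideal generated by $w^{-1}I'$ in the
local ring at $x_0$. This is the localization of $I'$ at $x_B$, transported to
$x_0$. With $\beta$ and $B'$ as above, (\ref{inter}) gives
\begin{equation}
(\beta - k)\,I'_{B'} \subseteq I'_B.
\label{cross}
\end{equation}
By (\ref{key}), the factor $\beta - k$ is a unit unless $\beta$ is one of the
$b_j$. Hence $I'_B$ depends only on the region of the arrangement of the
$\ell+1$ hyperplanes $b_j = 0$ which contains $B$.

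Consider the region where $b_j < 0$ and $b_i > 0$ for $i \ne j$. It contains a
translate of a full-dimensional cone. So the points $x_0 - \mu$, for those
$\mu \in \check{Q}$ with $\mu + A_\circ$ in this region, are Zariski dense. As
$I' \ne 0$, one of them is not a zero of $I'$, and $I'_B$ is the unit ideal
throughout the region. Now (\ref{cross}) shows that $b_j - k \in I'_B$ for
$B \subseteq pA_\circ$. The functions $b_j - k$ generate the maximal ideal at
$x_0$, and $I'_B$ is proper since $I' \subseteq I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lat} (ii)]
Let $I_{\le d}$ be the space of elements of $I$ of degree at most $d$. If it is
nonzero then it generates a nonzero stable ideal. By Lemma \ref{lem:local},
$\ell$ generic elements of it have a simple common zero at each point of $Z$,
so $d^\ell \ge p^\ell$. Thus $I_{\le p-1} = 0$.

Let $N$ be the ideal spanned by the leading forms of elements of $I$. It is
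$W$-stable and $S/N \cong \CC[Z]$ as $W$-modules. We claim that $N$ is stable
under the Dunkl operators
\[ \nabla_\mu = \partial_\mu - k \sum_{\alpha \in \Phi^+} (\alpha,\mu)\,
\frac{1 - s_\alpha}{(\alpha,\cdot)}. \]
It suffices to take $\mu \in \check{Q}$. Write the translation $t_\mu$ as a
reduced word in $s_0,\dots,s_\ell$ and let $T_\mu$ be the corresponding product
of the $T_i$. Modulo operators which lower degree by at least two,
\[ T_\mu - 1 = (t_\mu - 1) + k \sum_\beta \beta^{-1}(s_\beta - 1)\,t_\mu, \]
the sum being over the affine roots which are positive on $A_\circ$ and
negative on $\mu + A_\circ$. Each $\alpha \in \Phi^+$ contributes
$|(\alpha,\mu)|$ such roots, with gradient $-\alpha$ if $(\alpha,\mu) > 0$ and
$\alpha$ if $(\alpha,\mu) < 0$. So $T_\mu - 1$ lowers degree and acts on
leading forms as $-\nabla_\mu$. Since it preserves $I$, the claim follows.

Hence $S/N$ belongs to category $\oO$ of the rational Cherednik algebra with
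parameter $k$. Its class is an integer combination of the classes of the
standard modules $S \otimes E$, for $E$ an irreducible $W$-module; see
\cite{BEG, GGOR}. The Euler element defines the grading and places the
generators of $S \otimes E$ in degree $kh_E$, where
$h_E = \sum_{\alpha \in \Phi^+} (1 - \chi_E(s_\alpha)/\chi_E(1))$. The graded
character of $S/N$ therefore satisfies
\begin{equation}
\det(1 - qw)\,\chi_{S/N}(w,q) = \sum_E n_E\,\chi_E(w)\,q^{kh_E}
\label{groth}
\end{equation}
for some integers $n_E$. Note that $kh_V = kh = p$.

Set $q = 1$. If $\det(1-w) \ne 0$ then $w$ lies in no proper parabolic
subgroup. By part (i), $\chi_{S/N}(w,1)$ is then the number $r$ of
$\lambda \in D_p$ with $W_\lambda = W$, and $r \ge 1$ because of
$\lambda = 0$. Thus $\sum_E n_E\chi_E(w) = r\det(1-w)$ for all $w$. By a
theorem of Steinberg \cite[Ch.~V, \S 2, Exercise 3]{Bou}, the exterior powers
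of $V$ are irreducible and pairwise nonisomorphic. Hence $n_V = -r \ne 0$. On
the other hand $N$ vanishes in degrees less than $p$, so the coefficient of
$q^p$ on the left of (\ref{groth}) is minus the character of $N_p$. It follows
that $N_p \cong I_{\le p}$ contains a $W$-submodule $M \cong V_\CC^*$, which we
view inside $I_{\le p}$.

The difference between $T_0$ and the $k$-action of $s_{\tilde\alpha}$ lowers
degree and preserves $I$, so it kills $I_{\le p}$. Therefore $M$ is stable. By
Lemma \ref{lem:local}, the $k$-equivariant map given by an isomorphism
$V_\CC^* \to M$ has a simple zero at each of the $p^\ell$ points of $Z$. By
B\'ezout's theorem it has no other zero, and its degree $p$ part vanishes only
at the origin. The leading forms of $M$ then generate an ideal of codimension
$p^\ell$, which must be $N$. So $M = I_{\le p}$, and uniqueness follows from
Schur's lemma.
\end{proof}

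\section{The deformation}
\label{def}

Let $p = mh+1$ and $k = p/h$. Normalize the eigenvector $v$ of Section
\ref{nc} by $(\sigma,v) = 1$, where $\sigma$ is the first element of $\Pi$. Let
$F_1 = \Theta - \id$, with $\Theta$ as in (\ref{theta}), and let $F_0$ be the
map of Theorem \ref{thm:lat} (ii). The degree $p$ part of $F_0$ is a parking
map. Since $p \equiv 1 \pmod h$, it sends $v$ to a nonzero multiple of $v$. We
scale $F_0$ so that this multiple is $v$ itself, as it is for $\Theta$.

Averaging over $W$ defines a projection ${\rm Av}_\kappa$ from the space of
polynomial maps of degree at most $p$ onto the subspace of
$\kappa$-equivariant ones. It depends polynomially on $\kappa$. Put
\begin{equation}
F_\tau = {\rm Av}_{(1-\tau)k} \left( (1-\tau)F_0 + \tau F_1 \right),
\qquad \tau \in \CC.
\label{family}
\end{equation}
This agrees with the earlier notation for $\tau = 0, 1$. Both $F_0$ and $F_1$
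have $p^\ell$ simple zeros, so by Lemma \ref{lem:cover} the same holds for
$F_\tau$ outside a finite set of values of $\tau$. The paths
\[ \tau = s + \ii\epsilon s(1-s), \qquad 0 \le s \le 1, \]
avoid this set for all sufficiently small $\epsilon > 0$ and are homotopic in
its complement. Continuation along them is a well-defined bijection from $Z$
to the set of fixed points of $\Theta$.

\begin{theorem}
Continuation carries each set $Z_\lambda$ onto a $W$-orbit of fixed points of
$\Theta$. Together with {\rm (\ref{label})}, this defines a bijection
$\lambda \mapsto \pi$ from $D_{mh+1}$ to $\NC^m(W)$, under which $W_\lambda$
is conjugate to $W_{\pi_1}$.
\label{thm:def}
\end{theorem}

\begin{proof}
Let $\tau$ lie on the path and let $X_\tau$ be the zero set of $F_\tau$. As the
zeros are simple, the components of $F_\tau$ generate the ideal of $X_\tau$.
This ideal is stable under the $(1-\tau)k$-action, so $\CC[X_\tau]$ is a
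$W$-module. Polynomials which restrict to a basis of $\CC[X_\tau]$ do so for
all nearby $\tau$, and in such a basis the matrices of the elements of $W$
vary continuously. Hence the character of $\CC[X_\tau]$ is constant along the
path.

Call a nonempty intersection of $X_\tau$ with a $W$-orbit a \emph{block}. The
invariants of $\CC[X_\tau]$ are the image of $S^W$, that is, the functions
which are constant on blocks. So the number of blocks is constant. Points in
different blocks remain in different blocks under a small change of $\tau$. It
follows that continuation preserves the partition into blocks.

The ideal of a block $C$ is generated by the ideal of $X_\tau$ and a maximal
ideal of $S^W$. It is stable under the $(1-\tau)k$-action, which is linear
over $S^W$. By the argument above, the character of $\CC[C]$ is constant as
well. For $\tau = 0$ the blocks are the sets $Z_\lambda$, with modules
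$\CC[W/W_\lambda]$ by Theorem \ref{thm:lat}. For $\tau = 1$ they are the
$W$-orbits of fixed points of $\Theta$, with modules $\CC[W/W_{\pi_1}]$ by
(\ref{label}). Lemma \ref{lem:char} completes the proof.
\end{proof}

\begin{example} {\rm
Let $\Phi = A_1$ and $m = 1$, and use the simple root as the coordinate $x$.
Then $F_0 = (x - \frac{3}{2})(x^2 - \frac{1}{4})$, $F_1 = x^3 - x$ and
\[ F_\tau = \left(x - \tfrac{3}{2}(1-\tau)\right)
\left(x^2 - \tfrac{1}{4}(1 + 3\tau)\right). \]
The block $\{3/2\}$ of $\lambda = 0$ moves to the origin, which is labeled by
$\pi_1 = c$. The block $\{\pm 1/2\}$ moves to $\{\pm 1\}$, which is labeled by
$\pi_1 = 1$. Two zeros meet at $\tau = (7 - \sqrt{17})/6$, which is why the
path is pushed off the real axis. \qed}
\end{example}

\section{Floors, ceilings and bounded regions}
\label{reg}

Two steps remain. Theorem \ref{thm:ath} (ii) refers to floors rather than
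ceilings, and supports have not yet been taken into account. For $m=1$ the map
in the next lemma is the one studied by Panyushev (see \cite{AST}). The
corresponding enumerative statement for all $m$ is due to Thiel \cite{Th2}.

\begin{lemma}
For each dominant region $R$ of $\aA^m_\Phi$ there is a unique region $R'$,
contained in the same region of $\aA^{m-1}_\Phi$ as $R$, whose floors are the
ceilings of $R$. The map $R \mapsto R'$ is a bijection and the ceilings of $R$
form an antichain in $\Phi^+$.
\label{lem:row}
\end{lemma}

\begin{proof}
Fixing a dominant region $B$ of $\aA^{m-1}_\Phi$ amounts to fixing
$\iI_0,\dots,\iI_{m-1}$ in Theorem \ref{thm:ath} (i). The conditions for a
geometric chain in which $\iI_m$ or $\jJ_m$ occurs on the left hold for every
filter $\iI_m$, since $\jJ_0 = \emptyset$. The remaining conditions, together
with $\iI_m \subseteq \iI_{m-1}$, require $\iI_m$ to contain one fixed set and
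to avoid another. Hence the admissible filters $\iI_m$ are those lying between
two filters $\iI' \subseteq \iI''$. The regions in $B$ thus correspond to the
filters $\iI_m \sm \iI'$ of the poset $P_B = \iI'' \sm \iI'$.

The hyperplane $H_{\alpha,m}$ is a wall of $R$ if and only if reversing the
one inequality which it imposes on $R$ defines another region. So the floors
of $R$ are the minimal elements of the corresponding filter of $P_B$, and the
ceilings are the maximal elements of its complement. Every antichain of $P_B$
occurs exactly once in each of these two ways.
\end{proof}

The next lemma is a standard instance of the involution principle
\cite[Section 2.6]{Sta}.

\begin{lemma}
For $J \subseteq \Pi$ let $X^+_J$ and $Y^+_J$ be finite sets, and let $X_J$ and
$Y_J$ be the disjoint unions of the $X^+_K$ and of the $Y^+_K$ over
$K \subseteq J$. Bijections $\psi_J: X_J \to Y_J$, for all $J$, canonically
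determine bijections $\psi^+_J: X^+_J \to Y^+_J$.

Suppose further that a subgroup of $W_K$ is attached to each element of
$X^+_K$ and $Y^+_K$. If every $\psi_J$ preserves these subgroups up to
conjugacy in $W_J$, then so does every $\psi^+_J$.
\label{lem:inv}
\end{lemma}

\begin{proof}
By induction the $\psi^+_K$ with $K \subsetneq J$ form a bijection
$\psi': X_J \sm X^+_J \to Y_J \sm Y^+_J$. Given $x \in X^+_J$, apply $\psi_J$,
and then apply $\psi_J \circ (\psi')^{-1}$ for as long as the result is not in
$Y^+_J$. No element is repeated, because the maps are injective and $x$ is not
in the domain of $\psi'$. So the process ends, and we let $\psi^+_J(x)$ be its
outcome. The same process run from $Y^+_J$ gives the inverse. Every step
preserves the subgroup up to conjugacy in $W_J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X^+_J$ be the set of bounded dominant regions of $\aA^m_{\Phi_J}$ and
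$Y^+_J$ be the set of positive elements of $\NC^m(W_J)$. Attach to a region the
group generated by the reflections in its ceilings, and to $\pi$ the group
$W_{\pi_1}$.

If a dominant region $R$ has support $K$, then all positive roots outside
$\Phi_K$ exceed $m$ on $R$. In the coordinates $(\sigma,x)$, $\sigma \in \Pi$,
the region $R$ is then the product of an element of $X^+_K$ with copies of the
interval $(m,\infty)$, and it has the same ceilings as this element. All
elements of $X^+_K$ arise in this way. The same holds for $\Phi_J$ in place of
$\Phi$. So $X_J$ is the set of all dominant regions of $\aA^m_{\Phi_J}$, and
similarly $Y_J = \NC^m(W_J)$.

For irreducible $\Phi_J$ let $\psi_J$ be the composite
\[ R \ \mapsto \ R' \ \mapsto \ \lambda(R') \ \mapsto \ \pi \]
of the bijections of Lemma \ref{lem:row}, Theorem \ref{thm:ath} (ii) and
Theorem \ref{thm:def}, applied to $\Phi_J$. It preserves the attached subgroups
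up to conjugacy in $W_J$. For reducible $\Phi_J$ take the product of these maps
over the components. The disjoint union of the bijections $\psi^+_J$ of Lemma
\ref{lem:inv} satisfies (i) and (ii). Finally, the ceilings of $R$ are
linearly independent by Lemmas \ref{lem:row} and \ref{lem:so}, so their number
is $\rk(\pi_1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Choose the order on $\Pi$ so that $c$ is bipartite. Theorem \ref{thm:clus} (i)
and (ii), with Lemma \ref{lem:inv}, give bijections from the positive elements
of $\NC^m(W_J)$ to the facets of $\Delta^m_+(\Phi_J)$ for all $J$. Compose them
with the maps $\psi^+_J$ and adjoin the roots $-\sigma$ with
$\sigma \in \Pi \sm J$.
\end{proof}

It remains to justify the sentence which follows Theorem \ref{thm:main}. For a
complex $\Delta$ of dimension $d-1$ put
\[ H(\Delta) = \sum_i h_i(\Delta)\,x^{d-i}
= \sum_{F \in \Delta} (x-1)^{d-|F|}. \]
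Theorem \ref{thm:clus} (i) gives
$H(\Delta^m(\Phi)) = \sum_{J \subseteq \Pi} H(\Delta^m_+(\Phi_J))$. By Theorem
\ref{thm:clus} (iii), the left-hand side is also
$\sum_J \sum_{\pi \in Y^+_J} x^{\rk(\pi_1)}$. Induction on the rank, as in
\cite[Section 5]{AT}, shows that $h_{\ell-i}(\Delta^m_+(\Phi))$ counts the
positive multichains with $\rk(\pi_1) = i$.

\section{Remarks}
\label{remarks}

\noindent
1. Every step in our bijection is combinatorial except for Theorem
\ref{thm:def}. We do not know how to evaluate that step other than by
following the zeros of (\ref{family}) and computing monodromy. The problem of
finding a purely combinatorial rule with the properties of Theorem
\ref{thm:main} remains open, even for $m=1$.

\vspace{0.1 in}
\noindent
2. The continuation of Section \ref{def} matches points, and not only orbits.
It therefore gives a case-free bijection from the alcoves in $(mh+1)A_\circ$
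to the noncrossing parking functions $\Park^m(W)$.

\vspace{0.1 in}
\noindent
3. Theorem \ref{thm:lat} holds for every $p$ prime to $h$. This includes
$p = mh-1$, for which $D_p$ is in bijection with the bounded dominant regions
\cite[Section 4]{AT}. We have a noncrossing endpoint for the deformation only
when $p \equiv 1 \pmod h$. An equivariant map of degree $mh-1$ whose fixed
points are naturally labeled by positive multichains would remove the need for
Lemma \ref{lem:inv} in the case of bounded regions. It would be interesting to
find one.

\end{document}
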